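\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=22mm]{geometry}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem{notation}[theo]{Notation}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Xx}{\mathscr{X}}
\newcommand{\Nn}{\mathscr{N}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\ph}{\varphi}
\newcommand{\al}{\alpha}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\im}{\mathrm{im}\,}
\newcommand{\Vreg}{V^{\mathrm{reg}}}

\begin{document}

\title{Abelian Subgroups of Maximal Rank in Complex Braid Groups;\\ an Application to Automorphisms}
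\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $W\subset \GL(V)$ be a finite irreducible group of rank $n\geq 3$ generated by $n$ reflections of order $2$, not of type $\mathsf B_n$. Let $B$ be its braid group and $Z$ the center of $B$. We prove that every automorphism of $B/Z$ is induced by a linear or antilinear map of $V$ normalizing $W$. This determines the automorphism groups of the Artin groups of types $\mathsf E_6,\mathsf E_7,\mathsf E_8,\mathsf F_4,\mathsf H_3,\mathsf H_4$ and of the braid groups of $G(e,e,n)$, $G_{24}$, $G_{27}$, $G_{29}$, $G_{33}$, $G_{34}$. Outside type $\mathsf F_4$, the same rigidity holds for all injective homomorphisms to such groups of equal rank. The main tool is a description of the abelian subgroups of rank $n$ of $B$: each of them preserves a copy of $\ZZ^n$ in the dual Garside lattice, and the Burau representation embeds this copy as an apartment in a Bruhat--Tits building.
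\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2020).} 20F36 - 20F55 - 20F28

\section*{Introduction}

We first fix the objects. Let $V$ be a complex vector space of dimension $n$ and $W\subset\GL(V)$ a finite irreducible reflection group. We write $\Vreg$ for the complement of the reflecting hyperplanes. The pure braid group $P=\pi_1(\Vreg)$ and the braid group $B=\pi_1(\Vreg/W)$ fit into an exact sequence
\begin{equation}\label{PBW}
1\longrightarrow P\longrightarrow B\stackrel{p}{\longrightarrow} W\longrightarrow 1 .
\end{equation}
When $W$ is real, $B$ is an Artin group of spherical type. In~\cite{beck}, Beck describes the abelianizations of several subgroups lying between $P$ and $B$, and deduces the class of~(\ref{PBW}) in $H^2(W,P/[P,P])$. All these data come from the geometry of $\Vreg$. Here we ask whether the abstract group $B$ remembers this geometry.

We call $W$ \emph{admissible} if $n\geq 3$ and $W$ is generated by $n$ reflections of order $2$. These groups are listed in Section~\ref{sec-table}. Every irreducible well-generated group of rank at least $3$ has the same braid group as an admissible one~\cite{bessis}. Let $W'\subset\GL(V')$ be a second reflection group; the objects attached to it carry a prime. A linear or antilinear bijection $g:V\to V'$ with $gWg^{-1}=W'$ induces an isomorphism $B\to B'$, once a path between the base points is chosen. We call these isomorphisms \emph{geometric}, as well as those they induce modulo the centers $Z$ and $Z'$.

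Our main result (Theorem~\ref{theo-main}) says that, for $W$ admissible and not of type $\mathsf B_n$, \emph{every automorphism of $B/Z$ is geometric}. If $W$ is not of type $\mathsf F_4$ either, then so is every injective homomorphism $B/Z\to B'/Z'$ with $W'$ admissible of the same rank. We deduce the group $\Out(B)$ in Corollary~\ref{cor-out}. For example, it has order $2$ for
$$\mathsf E_6,\ \mathsf E_7,\ \mathsf E_8,\ \mathsf H_3,\ \mathsf H_4,\ G_{24},\ G_{27},\ G_{29},\ G_{33},\ G_{34}.$$

The automorphisms of $B$ were determined by Dyer and Grossman in type $\mathsf A_n$~\cite{dg}, by Charney and Crisp in type $\mathsf B_n$~\cite{cc}, by Soroko in type $\mathsf D_4$~\cite{soroko}, and by Castel and Paris in type $\mathsf D_n$ for $n\geq 6$~\cite{cp}. The last article treats all endomorphisms, and the injective endomorphisms in type $\mathsf A_n$ are described by Bell and Margalit~\cite{bm}. These works rest on actions on free groups or surfaces, whereas the groups of type $\mathsf E$ have no embedding by Dehn twists in a mapping class group~\cite{wajnryb}. As far as we know, the problem was open for the six exceptional real types and for the non real admissible groups. Type $\mathsf B_n$ is a true exception to our theorem, by~\cite{cc}. We do not treat $G_{31}$, nor the groups $G(de,e,n)$ with $d>1$, whose braid groups have finite index in the one of type $\mathsf B_n$.

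In place of a surface, we use Bessis' dual braid monoid together with the Burau representation. Section~\ref{sec-burau} relates them. Section~\ref{sec-abelian} is the core of the article. The Burau representation is not faithful in general, but we show that it is faithful on every abelian subgroup of rank $n$, and that it computes the Garside order there (Theorem~\ref{theo-apartment} and Proposition~\ref{prop-min}). Section~\ref{sec-application} applies this to homomorphisms. The last section contains a table of the outer automorphism groups.

The following facts will be used throughout. We write $d_1\leq\cdots\leq d_n=h$ for the degrees of $W$.

\begin{notation}[The dual braid monoid]\label{not-dual} Let $W$ be admissible.
\begin{enumerate}
\item[(a)] The generators of the monodromy, or \emph{braid reflections}, generate $B$, and their squares generate $P$. The group $B^{\mathrm{ab}}$ is free abelian on their conjugacy classes~\cite{bmr,beck}. There is only one class, except in types $\mathsf B_n$ and $\mathsf F_4$ where there are two. The \emph{length} $\ell:B\to\ZZ$ sends each braid reflection to $1$.

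\item[(b)] By~\cite{bessis}, there are a submonoid $B^+$ generated by finitely many braid reflections, the \emph{atoms}, and an element $\delta\in B^+$ of length $n$ normalizing $B^+$, with the following properties. The order defined by $u\leq v\Leftrightarrow u^{-1}v\in B^+$ has meets $\wedge$ and joins $\vee$, and its intervals are finite. Every atom is $\leq\delta$, and every element of $B$ lies between two powers of $\delta$. The center $Z$ is generated by a power $\beta$ of $\delta$ and contains $\pi=\delta^h$. The group $B$ has cohomological dimension $n$.

\item[(c)] The elements of $[1,\delta]$ are called \emph{simple}, and $p$ is injective on them. If $u,v\in B^+$ and $uv$ is simple, then so are $u$, $v$, $uvu^{-1}$ and $v^{-1}uv$. The simple elements, with these partial products, give a presentation of $B$. The factorizations of $\delta$ into $n$ atoms are connected by the Hurwitz moves $(r,r')\mapsto(rr'r^{-1},r)$ on consecutive factors, so each of them generates $B$. All this is again in~\cite{bessis}.

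\item[(d)] The element $c=p(\delta)$ is a Coxeter element. Its eigenvalues are the $\zeta^{1-d_j}$, where $\zeta=\exp(\pm 2i\pi/h)$. The eigenvalue $\zeta$ is simple and has an eigenvector in $\Vreg$, and the centralizer of $c$ is $\langle c\rangle$~\cite{springer}. For $w$ simple, $p(w)$ is a Coxeter element of the parabolic subgroup $W_w$ which fixes $\ker(p(w)-1)$ pointwise~\cite[Lemma 7.3]{bessis}. We call $w$ \emph{irreducible} if $W_w$ is.

\item[(e)] If $W$ is not of type $\mathsf B_n$, each class of braid reflections contains two atoms $s\neq t$ such that $st$ is simple and $sts=tst$. This is read off from the Artin presentations and from those of~\cite{bc,bmi}.
\end{enumerate}
\end{notation}

Finally, $\Oo=\CC[[q]]$ and $\KK=\CC((q))$. A \emph{lattice} will always be a free $\Oo$-submodule of rank $n$ of $V\otimes\KK$. We write $(e_i)$ for the canonical basis of $\ZZ^n$ and $\un=e_1+\cdots+e_n$, and we order $\ZZ^n$ coordinatewise.

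\section{The Burau Representation and the Dual Braid Monoid}\label{sec-burau}

The Burau representation of $B$ is the reflection representation of its Hecke algebra. We need a formula for it on simple elements. Its ingredients are known: moved spaces are used as in~\cite{bw}, the hermitian form is Squier's in type $\mathsf A$~\cite{squier}, and the relation with the dual Garside structure is studied in that type in~\cite{ci}.

Let $U$ be a representation of $W$ of dimension $n$, without nonzero fixed vector, on which the reflections act as reflections. The main example is $U=V$. We fix an invariant hermitian product, we let $B$ act through $p$, and we set $M(b)=\im(b-1)$. For an atom $r$, a unit vector of the line $M(r)$ is a \emph{root} of $r$.

If $\delta=r_1\cdots r_n$ with atoms $r_i$, then the $p(r_i)$ generate $W$, so their roots form a basis of $U$. A vector fixed by $c$ is therefore fixed by $r_1$, then by $r_2$, and so on. Thus $M(\delta)=U$. Since $M(uv)\subset M(u)+M(v)$, every factorization $\delta=u_1\cdots u_k$ in $B^+$ gives $U=\bigoplus M(u_i)$ with $\dim M(u_i)=\ell(u_i)$. For $w$ simple, let $E_w$ be the projection onto $M(w)$ along $M(\delta w^{-1})$.

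\begin{prop}[The Burau formula]\label{prop-burau}
There is a representation $\rho_U$ of $B$ on $U\otimes\CC[q^{\pm1}]$ such that
$$\rho_U(w)=1+E_w(qc-1)\qquad\text{for $w$ simple.}$$
It specializes to $U$ at $q=1$. We have $\rho_U(\delta)=qc$, and each braid reflection has eigenvalues $(-q,1,\ldots,1)$ and fixes a hyperplane. If $w\leq v$ are simple, then $\rho_U(w)=1+E_w(qv-1)$ on $M(v)$.
\end{prop}

\begin{proof}
Write $\delta=w'w$. The identity $c-1=(w-1)+(w'-1)w$ gives
\begin{equation}\label{eq-wall}
w-1=E_w(c-1).
\end{equation}
Now let $\delta=w'uv$ in $B^+$. The kernel of $E_u$ is contained in $M(w')+uM(v)$, so it equals this space by dimension. It contains $cM(v)=w'uM(v)$, hence $E_ucE_v=0$. On the decomposition $U=M(w')\oplus M(u)\oplus M(v)$ we check that $E_v+E_u(1-E_v)=E_{uv}$. Therefore
$$\rho_U(u)\rho_U(v)=1+\bigl(E_v+E_u(1-E_v)+qE_ucE_v\bigr)(qc-1)=\rho_U(uv).$$
For an atom $r$, the map $E_r$ has rank one and trace $1$, and $E_rc$ has trace $-1$ by~(\ref{eq-wall}). So $\rho_U(r)$ has the stated eigenvalues and is invertible. Thus $\rho_U$ is well defined, and~(\ref{eq-wall}) gives its value at $q=1$. For the last assertion, write $\delta=v'v$. Then $c-v$ has its image in $M(v')\subset\ker E_w$.
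\end{proof}

We set $\rho=\rho_V$, and we attach to $u\in B$ the lattice $\Lambda(u)=\rho(u)(V\otimes\Oo)$.

\begin{lem}[Local injectivity]\label{lem-lattice}
We have $\Lambda(u\delta)=q\Lambda(u)$. If $u\leq v$, then $\Lambda(v)$ is contained in $\Lambda(u)$ with colength $\ell(u^{-1}v)$. The map $\Lambda$ is injective on each interval $[u,u\delta]$.
\end{lem}

\begin{proof}
The first two assertions follow from Proposition~\ref{prop-burau}. For the third, we may take $u=1$. For $w$ simple, $\Lambda(w)/q\Lambda(1)$ is $\ker E_w$, which equals $(c-1)M(w)^\perp$ by~(\ref{eq-wall}). So $\Lambda(w)$ and $M(w)$ determine each other. Together they determine $E_w$, hence $p(w)$, hence $w$.
\end{proof}

\begin{lem}[The hermitian form]\label{lem-form}
For $|q|=1$, the specialization $\rho_q$ preserves a nonzero hermitian form $H_q$. The set of $q$ for which $H_q$ is definite is contained in an open half circle.
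\end{lem}

\begin{proof}
Let $q=e^{i\theta}$ with $0\leq\theta<2\pi$, and let $q^{1/2}=e^{i\theta/2}$. We set
$$H_q(x,y)=q^{-1/2}\langle(qc-1)(c-1)^{-1}x,y\rangle .$$
Write the eigenvalues of $c$ as $e^{i\theta_j}$ with $0<\theta_j<2\pi$. In an orthonormal eigenbasis of $c$, the form is diagonal with real entries $\sin((\theta+\theta_j)/2)/\sin(\theta_j/2)$. They do not all vanish, as $c$ is not scalar. They are nonzero of the same sign exactly on an open arc of length $2\pi-(\max\theta_j-\min\theta_j)=2\pi d_1/h$. We have $2d_1\leq h$ by the table of Section~\ref{sec-table}.

Let $r$ be an atom with root $\al$. By~(\ref{eq-wall}), $\rho_q(r)x=x-2q^{1/2}H_q(x,\al)\al$. Its eigenvalue on $\al$ is $-q$, so $2H_q(\al,\al)=q^{1/2}+q^{-1/2}$. These two identities show that $\rho_q(r)$ preserves $H_q$.
\end{proof}

We set $N=|W|$ and $z_w=w^N$ for $w$ simple. These elements play the role of Dehn twists.

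\begin{lem}[Twists]\label{lem-twist} Let $w$ be simple.
\begin{enumerate}
\item[$(i)$] The element $z_w$ commutes with every simple $u\leq w$. The map $\rho_U(z_w)$ is $q^N$ on $M(w)$ and the identity on the quotient by $M(w)$.
\item[$(ii)$] If $w\neq\delta$ is irreducible, there is an irreducible simple element $v>w$ of length $\ell(w)+1$.
\item[$(iii)$] Let $u<w<v$ be simple elements of consecutive lengths, with $v$ irreducible. There is a $w'$ with $u<w'<v$ such that no nontrivial power of $z_{w'}$ commutes with $z_w$.
\end{enumerate}
\end{lem}

\begin{proof}
$(i)$ Conjugation by $w$ permutes $[1,w]$, and $p$ is injective on this set. The second assertion follows from Proposition~\ref{prop-burau}.

$(ii)$ Write $\delta=wr_1\cdots r_k$ with atoms $r_j$. As $W$ is irreducible, the root of some $r_j$ is not orthogonal to $M(w)$. Then $v=wr_j$ is simple, by Hurwitz moves, and irreducible.

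$(iii)$ A Hurwitz move gives a $w'\neq w$ with $u<w'<v$. We have $M(w')\neq M(w)$ by the proof of Lemma~\ref{lem-lattice}. Write $v=rw=w'r'$ and let $\al$ be a root of $r$. By Proposition~\ref{prop-burau}, the eigenspaces of $\rho(z_w)$ in $M(v)\otimes\KK$ are $M(w)\otimes\KK$ and the line spanned by $y=\sum_{k\geq0}q^kv^k\al$.

Suppose that a nontrivial power of $z_{w'}$ commutes with $z_w$. Then $M(w')\otimes\KK$ is stable under $\rho(z_w)$, so it contains $y$. Thus $M(w')$ contains all the $v^k\al$. By Notation~\ref{not-dual}(d), $v$ has a simple eigenvalue on $M(v)$, with an eigenvector $x$ lying on no hyperplane of $W_v$. As $x$ is not orthogonal to $\al$, it lies in the span of the $v^k\al$, hence in $M(w')$. But $M(w')$ is the image under $v-1$ of $M(v)\cap\ker(r'-1)$, and $v-1$ is invertible on $M(v)$. So $r'$ fixes $x$, a contradiction.
\end{proof}

\section{Abelian Subgroups of Maximal Rank}\label{sec-abelian}

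In this section, $T$ is a subgroup of $B$ isomorphic to $\ZZ^n$ and containing $Z$. We first construct a copy of $\ZZ^n$ in $(B,\leq)$ on which $T$ acts by translations, and we compute its image under $\Lambda$. We then study the subgroups of $T$ of corank one.

\subsection{Flats}

The next statement is a flat torus theorem, in the spirit of~\cite{dl}. The metric space $\Xx$ in its proof is the one attached to a Garside structure by Haettel~\cite{haettel}.

\begin{prop}[The flat]\label{prop-flat}
There are an injective homomorphism $\nu:T\to\ZZ^n$ and an injective map $F:\ZZ^n\to B$ such that
$$aF(x)=F(x+\nu(a)),\qquad F(x+\un)=F(x)\delta\qquad(a\in T,\ x\in\ZZ^n),$$
and such that every $F(x)^{-1}F(x+e_i)$ is an atom.
\end{prop}

\begin{proof}
\emph{The positive cone.} Let $T^+$ be the set of $a\in T$ such that $\{a^k,\ k\geq0\}$ is bounded below. The bounds may be taken among the powers of the central element $\pi$. So $T^+$ is a monoid, its finitely generated submonoids are bounded below, and it contains $a$ as soon as it contains a positive power of $a$.

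Let $S\subset T^+$ be finite, and let $u$ be the meet of the monoid generated by $S$. Then $u\leq au$ for $a\in S$, that is, $u^{-1}Su\subset B^+$. Let $S$ increase to $T^+$, starting from a generating set of $T$. As $B^+$ has finitely many elements of each length, the homomorphisms $a\mapsto u^{-1}au$ so obtained are finite in number, and one of them works for every $S$. After conjugating $T$, we may thus assume that $T^+=T\cap B^+$.

We write $T_\RR=T\otimes\RR$ additively and we set $\un=\pi/h\in T_\RR$. Let $C$ be the closed convex cone spanned by $T^+$. Its interior contains $\un$, and the points of $T$ in its interior belong to $T^+$. It contains no line. Otherwise $(\pi-C)\cap(-\pi+C)$ would be a symmetric convex set of infinite volume, and the interval $[\pi^{-1},\pi]$ would contain infinitely many elements of $T$. So if we set
$$t(y)=\max\{s\in\RR,\ y-s\un\in C\},$$
then $\max(-t(y),-t(-y))$ is a norm on $T_\RR$.

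\emph{The space $\Xx$.} Let $\Xx$ be the set of nondecreasing maps $f:\RR\to B$ with $f(s+1)=f(s)\delta$, the values at the jumps being ignored. It is ordered pointwise. We set
$$\tau(f,f')=\max\{s,\ f(\,\cdot+s)\leq f'\},\qquad d(f,f')=\max(-\tau(f,f'),-\tau(f',f)).$$
Then $\tau(f,f'')\geq\tau(f,f')+\tau(f',f'')$, and $d$ is a metric. We embed the ordered set $B$ in $\Xx$ by sending $u$ to the map $s\mapsto u\delta^{\lfloor s\rfloor}$.

Consider a chain $u_0<\cdots<u_n=u_0\delta$. The $f$ whose values on $(0,1)$ belong to this chain form an $n$-simplex with vertices $u_i$. It has coordinates $1\geq\xi_1\geq\cdots\geq\xi_n\geq0$, where $\xi_i$ is the measure of $\{s\in(0,1),\ f(s)\geq u_i\}$. In these coordinates,
\begin{equation}\label{eq-tau}
\tau(\xi,\xi')=\min_i(\xi_i'-\xi_i).
\end{equation}
These simplices make $\Xx$ a simplicial complex of dimension $n$, and a bounded subset meets finitely many of them.

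\emph{An isometric embedding.} For $y\in T_\RR$, we set
$$\Phi(y)=\bigvee\{a\delta^k,\quad a\in T,\ k\in\ZZ,\ y-a-k\un\in C\}.$$
This join exists. Indeed, choose $j$ with $j\pi-y\in C$, and for $(a,k)$ as above let $l=\lceil k/h\rceil$. Then $(j+1-l)\pi-a$ is interior to $C$, so $a\delta^k\leq a\pi^l\leq\pi^{j+1}$. The map $\Phi$ is nondecreasing for the order defined by $C$, and $\Phi(y+a+k\un)=a\Phi(y)\delta^k$.

Let $\Psi(y)\in\Xx$ be the map $s\mapsto\Phi(y+s\un)$. Then $\tau(\Psi(y),\Psi(y'))\geq t(y'-y)$, so $\Psi$ is continuous. We claim that equality holds. First, $\tau(f,af)\leq t(a)$ for $f\in\Xx$ and $a\in T$. For if $f(\,\cdot+jh/k)\leq af$ with $k>0$, then $\pi^jf\leq a^kf$, so $a^k\pi^{-j}\in T^+$ and $jh/k\leq t(a)$. For $y'=y+a/m$ with $m\geq1$, we deduce
$$t(a)\geq\tau(\Psi(y),\Psi(y+a))\geq\tau(\Psi(y),\Psi(y'))+(1-1/m)\,t(a).$$
This proves the claim when $y'-y$ is rational, and continuity gives the general case. In particular $\Psi$ is an isometric embedding, and its image is closed.

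\emph{The image of $\Psi$.} We now use the rank of $T$. By invariance of domain, the image meets each open $n$-simplex in an open and closed subset. The preimage of the $(n-1)$-skeleton has empty interior. So the image is a union of closed $n$-simplices. On each of them $\Psi^{-1}$ is affine, because a bijective isometry between connected open subsets of normed spaces is affine~\cite{mankiewicz}. By~(\ref{eq-tau}), there are linear coordinates on $T_\RR$ such that $t(y)=\min y_i$. They are unique up to order, so on each simplex they agree with the $\xi_i$ up to order and translation. In these coordinates $\un=(1,\ldots,1)$.

The preimages of the simplices form a locally finite closed cover of $T_\RR$. The vertices of each of them are congruent modulo $\ZZ^n$, and two of them which meet share a vertex. By connectedness, all the vertices lie in one coset $y^0+\ZZ^n$. Conversely, a point of this coset has integral coordinates $\xi$ in a simplex containing it, so it is a vertex. We set $F(x)=\Psi(y^0+x)\in B$, and we let $\nu(a)$ be the vector of coordinates of $a$. It is integral since $a$ permutes the vertices. Finally, a maximal chain from $x$ to $x+\un$ is sent to a strictly increasing chain with $n$ steps and total length $\ell(\delta)=n$. So each step is an atom.
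\end{proof}

\begin{theo}[The apartment]\label{theo-apartment}
There is a basis $(b_1,\ldots,b_n)$ of $V\otimes\KK$ such that
$$\Lambda(F(x))=\bigoplus_i q^{x_i}\Oo b_i\qquad\text{for all $x\in\ZZ^n$.}$$
The group $\rho(T)$ is diagonal in this basis. Its characters $\chi_i:T\to\KK^\times$ are distinct, and $\chi_i(a)$ has valuation $\nu_i(a)$. In particular, $\rho$ is injective on $T$.
\end{theo}

\begin{proof}
Set $L(x)=\Lambda(F(x))$. By Lemma~\ref{lem-lattice}, $L(x+\un)=qL(x)$, and the $L(x+e_i)$ are distinct sublattices of colength one in $L(x)$. So for $j\neq i$, the natural map $L(x+e_j)/L(x+e_j+e_i)\to L(x)/L(x+e_i)$ is bijective. By iteration,
\begin{equation}\label{eq-iso}
L(x')/L(x'+e_i)\stackrel{\sim}{\longrightarrow}L(x)/L(x+e_i)\qquad\text{if $x\leq x'$ and $x_i=x_i'$.}
\end{equation}
Fix $i$ and set $x^k=k(\un-e_i)$. Applying~(\ref{eq-iso}) to $x^k+je_i\leq x^{k+1}+je_i$ for $0\leq j<k$, we get
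$$L(x^k)=L(x^{k+1})+q^kL(0).$$
By~(\ref{eq-iso}) again, $L(x^1)$ contains a vector outside $L(e_i)$. We correct it successively by elements of $q^kL(0)$, for $k\geq 1$. In the limit we obtain a vector $b_i\in\bigcap_kL(x^k)$ outside $L(e_i)$. Any $x$ with $x_i=0$ is below some $x^k$, so $b_i$ generates $L(x)/L(x+e_i)$. Hence $q^{x_i}b_i$ generates $L(x)/L(x+e_i)$ for every $x$. Going along a maximal chain from $x$ to $x+\un$, we see that the $q^{x_i}b_i$ generate $L(x)/qL(x)$. So they form a basis of $L(x)$.

We have $\Oo b_i=\bigcap_{x_i=0}L(x)$, whence $\rho(a)\Oo b_i=q^{\nu_i(a)}\Oo b_i$. The other assertions follow, since $\nu$ is injective with image of finite index.
\end{proof}

\begin{rem}[Stable lattices]\label{rem-fitting}
Let $g$ be diagonal in the basis $(b_i)$, with eigenvalues in $\Oo$. Consider the coordinate projection onto the span of those $b_i$ whose eigenvalue is not a unit. It is a polynomial in $g$ with coefficients in $\Oo$, since the two corresponding factors of the characteristic polynomial have a unit as resultant. So it preserves every lattice stable under $g$.
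\end{rem}

\subsection{Subgroups of corank one}

Let $T_0\subset T$ be a subgroup of rank $n-1$ containing $Z$. Let $T_0^+$ be the set of $a\in T_0$ such that the eigenvalues of $\rho(a)$ lie in $\Oo$, that is, such that $\nu(a)\geq0$. We define
$$\Min(T_0)=\{u\in B,\quad u\leq au\ \text{ for all } a\in T_0^+\}.$$
This set depends only on $T_0$, and not on $T$. It contains $F(\ZZ^n)$. It is stable under $\wedge$ and $\vee$, under right multiplication by $\delta^{\pm1}$, and under left multiplication by the centralizer of $T_0$.

\begin{prop}[Global injectivity]\label{prop-min}
The map $\Lambda$ is injective on $\Min(T_0)$.
\end{prop}

\begin{proof}
A \emph{step} is a pair $(u,v)$ in $\Min(T_0)$ with $u\leq v\leq u\delta$. For any $u,u'\in\Min(T_0)$, the elements $u\vee u'\delta^j$ give a sequence of steps from $u$ to some $u'\delta^k$.

The span of $\nu(T_0)$ is a rational hyperplane $\sum\gamma_iy_i=0$ with $\sum\gamma_i=0$. Among the supports of the elements of $\nu(T_0^+)$ are the sets $\{i\}$ with $\gamma_i=0$ and the sets $\{i,j\}$ with $\gamma_i>0>\gamma_j$. For $u\in\Min(T_0)$, the lattice $\Lambda(u)$ is stable under $\rho(T_0^+)$. By Remark~\ref{rem-fitting}, it is stable under the coordinate projections associated to these sets.

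Suppose first that at least three of the $\gamma_i$ are nonzero. Then these sets separate the indices, so each $\Lambda(u)$ is of the form $\Lambda(F(x))$. If $(F(x),v)$ is a step, then $\Lambda(v)=\Lambda(F(x'))$ with $x\leq x'\leq x+\un$, and $v=F(x')$ by Lemma~\ref{lem-lattice}. Thus $\Min(T_0)=F(\ZZ^n)$, and Theorem~\ref{theo-apartment} concludes.

We may now assume that the hyperplane is $y_1=y_2$. With $\Pi=\KK b_1\oplus\KK b_2$, we can write
$$\Lambda(u)=(\Lambda(u)\cap\Pi)\oplus\bigoplus_{k\geq3}q^{x_k(u)}\Oo b_k\qquad(u\in\Min(T_0)).$$
For $k\geq3$, choose $a_k\in T_0$ such that $\nu(a_k)$ is a positive multiple of $e_k$. The determinant of $\rho(a_k)$ on $\Pi$ is a unit, so $\Lambda(a_ku)$ differs from $\Lambda(u)$ only by a larger $x_k$. We set
$$\theta_k(u)=a_ku\wedge u\delta .$$
Then $\theta_k(u)>u$, and $\Lambda(\theta_k(u))$ contains $\Lambda(a_ku)+q\Lambda(u)$. So $\theta_k$ raises $x_k$ by one and leaves the other summands unchanged. In the same way, $u\mapsto a_k^{-1}u\vee u\delta^{-1}$ lowers $x_k$ by one, and it is inverse to $\theta_k$ by Lemma~\ref{lem-lattice}. Thus the $\theta_k$ are automorphisms of the ordered set $\Min(T_0)$. Their formula shows that they commute with each other and with $u\mapsto u\delta$. Let $\Theta$ be the abelian group generated by all these maps.

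Let $(u,v)$ be a step with $x_k(v)>x_k(u)$. We claim that $(u,\theta_k^{-1}(v))$ is a step. If not, $u\vee\theta_k^{-1}(v)=v$, because $v$ covers $\theta_k^{-1}(v)$. Both terms of this join are $\leq\theta_k^{-1}(u\delta)$. So $v\leq\theta_k^{-1}(u\delta)$ and $x_k(v)\leq x_k(u)$, a contradiction.

In any step $(u,v)$, we can therefore move $v$ within its $\Theta$-orbit so that $x_k(v)=x_k(u)$ for all $k\geq3$. Let us call such a step \emph{reduced}. By Lemma~\ref{lem-lattice}, a reduced step is determined by $u$ and $\Lambda(v)\cap\Pi$. Its length $\ell(u^{-1}v)$ is $0$, $1$ or $2$. If it is $0$ or $2$, then $v\in\Theta u$; in the second case the step is the reduction of $(u,u\delta)$.

Consider the graph with vertex set $\Min(T_0)/\Theta$ in which $\Theta u$ and $\Theta v$ are adjacent when $(u,v)$ is a reduced step of length $1$. This relation is symmetric, as one sees by reducing $(v,u\delta)$, and the graph is connected. The map $u\mapsto\Lambda(u)\cap\Pi$ induces a locally injective morphism from this graph to the tree of homothety classes of lattices of $\Pi$. Such a morphism is injective. So $\Lambda(u)=\Lambda(u')$ implies that $u'=\theta(u)$ for some $\theta\in\Theta$, and comparing the summands gives $\theta=1$.
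\end{proof}

\begin{cor}[Walls]\label{cor-wall}
Suppose that $T$ has infinite index in the centralizer of $T_0$. Then there is a unique pair $\{j,k\}$ such that $\chi_j=\chi_k$ on $T_0$, and $\nu(T_0)$ spans the hyperplane $y_j=y_k$.
\end{cor}

\begin{proof}
Suppose that the $\chi_i$ are distinct on $T_0$, and let $g$ centralize $T_0$. Then $\rho(g)$ is diagonal, so $\Lambda(gF(0))=\Lambda(F(x))$ for some $x$. Proposition~\ref{prop-min} gives $gF(0)=F(x)$. As $T$ has finitely many orbits on $F(\ZZ^n)$, it has finite index in the centralizer, contrary to the hypothesis. So the pair exists. The rest follows by taking valuations, since $\nu(T_0)$ spans a hyperplane.
\end{proof}

\section{An Application to Automorphisms}\label{sec-application}

We can now state the main theorem and its corollaries. Let $\Nn$ be the group of linear or antilinear bijections of $V$ which normalize $W$. It always contains an antilinear element~\cite{mm}. Such an element induces an automorphism $\iota$ of $B$ sending braid reflections to inverses of braid reflections.

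\begin{theo}[Rigidity]\label{theo-main}
Let $W$ and $W'$ be admissible of the same rank, and let $\overline\ph:B/Z\to B'/Z'$ be an injective homomorphism. Assume one of the following.
\begin{enumerate}
\item[$(i)$] $W$ is not of type $\mathsf B_n$ or $\mathsf F_4$.
\item[$(ii)$] $W=W'$ is of type $\mathsf F_4$ and $\overline\ph$ is bijective.
\end{enumerate}
Then $\overline\ph$ is a geometric isomorphism.
\end{theo}

\begin{cor}[Outer automorphisms]\label{cor-out}
Let $W$ be admissible, not of type $\mathsf B_n$. Then $\Out(B/Z)\simeq\Nn/\CC^\times W$. If $W$ is not of type $\mathsf F_4$, every automorphism of $B$ is geometric and $\Out(B)\simeq\Nn/\CC^\times W$. In type $\mathsf F_4$, we have $\Out(B)\simeq D_\infty\times\ZZ/2$, where $D_\infty$ is the infinite dihedral group.
\end{cor}

\begin{cor}[Embeddings]\label{cor-embedding}
Let $W$ and $W'$ be admissible of the same rank, with $W$ not of type $\mathsf B_n$ or $\mathsf F_4$. Every injective homomorphism $B\to B'$ is the product of a geometric isomorphism and a homomorphism $B\to Z'$. In particular, none exists unless $W$ and $W'$ are isomorphic reflection groups.
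\end{cor}

The proof of the theorem occupies the next three subsections. We show in turn that $\overline\ph$ sends braid reflections to elements acting projectively as reflections in the Burau representation, that it preserves the parameter $q$, and that it preserves the atoms up to conjugation.

The group $B'$ is the fiber product of $B'/Z'$ and $\ZZ$ over $\ZZ/\ell(Z')$, and $B^{\mathrm{ab}}$ is free abelian. So $\overline\ph$ lifts to a homomorphism $\ph:B\to B'$, and $\ph^{-1}(Z')=Z$. We fix such a lift. The results of Section~\ref{sec-abelian} will be applied to $B'$.

\subsection{First step: reflections}

A \emph{monomial} is an element of $\CC^\times q^{\ZZ}$.

\begin{lem}[Two eigenvalues]\label{lem-two}
Let $s\in B$ be a braid reflection. There are a monomial $\lambda_s$ and a nonconstant monomial $Q_s$ such that $\rho'\ph(s)$ is diagonalizable with eigenvalues $(-Q_s\lambda_s,\lambda_s,\ldots,\lambda_s)$.
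\end{lem}

\begin{proof}
After a conjugation, we take $s$ and $t$ as in Notation~\ref{not-dual}(e). By Lemma~\ref{lem-twist}$(ii)$, there is a chain $w_1<\cdots<w_n=\delta$ of irreducible simple elements with $w_1=s$ and $w_2=st$. Set $g_1=s$ and $g_i=z_{w_i}$ for $1<i<n$. By Lemma~\ref{lem-twist}$(i)$, these elements commute and are independent modulo $Z$. So $Z'$ and the $\ph(g_i)$ generate a subgroup $T\simeq\ZZ^n$ of $B'$. Let $T_i$ be the subgroup obtained by omitting $\ph(g_i)$.

Apply Lemma~\ref{lem-twist}$(iii)$ to $w_{i-1}<w_i<w_{i+1}$, with $w_0=1$. It gives an element which commutes with the $g_j$ for $j\neq i$, and no nontrivial power of which commutes with $g_i$. The same is true after applying $\ph$, because a commutator lying in $Z$ has length zero and is trivial. So $T$ has infinite index in the centralizer of $T_i$. By Corollary~\ref{cor-wall}, exactly one pair of characters of $T$ agree on $T_i$. We call this pair the $i$-th \emph{edge}.

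The $n-1$ hyperplanes spanned by the $\nu(T_i)$ meet in the line $\RR\un$. So the edges form a connected graph on $\{\chi_1,\ldots,\chi_n\}$, which must be a tree. As $\ph(g_i)\in T_j$ for $j\neq i$, the value $\chi_k(\ph(g_i))$ depends only on the side of the $i$-th edge on which $\chi_k$ lies. Moreover $\nu(\ph(g_i))\notin\RR\un$. Hence \emph{$\rho'\ph(g_i)$ has exactly two eigenvalues, and their valuations differ.}

The absolute Galois group of $\CC(q)$ permutes the $\chi_k$ and preserves each edge. As $n\geq3$, it fixes each vertex. So the $\chi_k(a)$ lie in $\CC(q)$. They are integral over $\CC[q^{\pm1}]$, as are their inverses, so they are monomials.

It remains to find the multiplicities of the two eigenvalues $\lambda,\mu$ of $\rho'\ph(s)$. Number the characters so that the first edge is $\{\chi_1,\chi_2\}$. Both $\ph(s)$ and $\ph(t)$ centralize $T_1$. So they preserve the plane $\KK b_1\oplus\KK b_2$ and each line $\KK b_k$ with $k\geq3$. On each of these spaces they are conjugate, because $sts=tst$. The element $\ph(g_2)=\ph(st)^N$ lies in $T_1$. It acts on the plane by a scalar whose square is $(\lambda\mu)^{2N}$, and on each line by $\lambda^{2N}$ or $\mu^{2N}$, according to the eigenvalue of $\ph(s)$ there. These three scalars have distinct valuations, and only two can occur. So $\ph(s)$ has the same eigenvalue on all the lines.
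\end{proof}

The monomial $\lambda_s$ depends only on the class of $s$. We can thus define a representation
$$\sigma:B\longrightarrow\GL(V'\otimes\CC[q^{\pm1}]),\qquad\sigma(s)=\lambda_s^{-1}\rho'\ph(s).$$
For each braid reflection $s$, the map $\sigma(s)-1$ has rank one, and
\begin{equation}\label{eq-hecke}
\sigma(s)^2=(1-Q_s)\sigma(s)+Q_s .
\end{equation}
Replacing $\ph$ by $\ph\iota$ inverts the $Q_s$.

\subsection{Second step: the parameter}

\begin{lem}[The parameter is preserved]\label{lem-parameter}
After replacing $\ph$ by $\ph\iota$ if necessary, there is an $\varepsilon\in\CC^\times$ such that $Q_s=\varepsilon q$ for all $s$. The specialization of $\sigma$ at $q=\varepsilon^{-1}$ is an irreducible representation $U$ of $W$.
\end{lem}

\begin{proof}
\emph{Case $(i)$.} All the $Q_s$ equal one monomial $Q=\varepsilon q^m$, with $m\neq0$. Since $\rho'$ has finite image at $q=1$, the coefficients of $Q$ and $\lambda_s$ are roots of unity. So for $|q|=1$, the specialization $\sigma_q$ preserves the form $H'_q$ of Lemma~\ref{lem-form}.

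Let $q_0$ be one of the $|m|$ solutions of $Q=1$. By~(\ref{eq-hecke}), $\sigma_{q_0}$ is a representation $U$ of $W$, on which the reflections act as reflections. The derivative of $\sigma$ at $q_0$ is then additive on $P$. By~(\ref{eq-hecke}) again, its value on $s^2$ is a multiple of $1-\sigma_{q_0}(s)$. So its value on $\pi$ kills the fixed vectors of $U$. But $\sigma(\pi)$ is a scalar, because $\ph(\pi)\in Z'$, and this scalar is a nonconstant monomial, as its determinant shows. Hence $U$ has no nonzero fixed vector. Each reflection acts nontrivially on only one irreducible summand of $U$, and the reflections are all conjugate. So $U$ is irreducible.

The nonzero invariant form $H'_{q_0}$ is therefore definite. By Lemma~\ref{lem-form}, the $|m|$ equally spaced points $q_0$ lie in an open half circle. Hence $|m|=1$.

\emph{Case $(ii)$.} Let $s_1,\ldots,s_4$ be the Artin generators. Let $Q_1=\varepsilon_1q^{m_1}$ be the monomial of $s_1,s_2$, and $Q_2=\varepsilon_2q^{m_2}$ that of $s_3,s_4$. Write $\sigma(s_i)=1-\al_i\otimes f_i$ over $\CC[q^{\pm1}]$, and set $k_{ij}=f_i(\al_j)$. Four such maps act irreducibly in dimension $4$ if and only if the matrix $(k_{ij})$ is invertible and the directed graph of its nonzero entries is strongly connected.

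As $\overline\ph$ is onto, $\sigma$ and $\rho'$ have the same projective image. So $\sigma$ is irreducible over $\CC(q)$. The braid relations then give $k_{ij}=0$ for $|i-j|>1$, and
$$k_{12}k_{21}=Q_1,\qquad k_{23}k_{32}=Q_1+Q_2,\qquad k_{34}k_{43}=Q_2 .$$
The diagonal entries are $1+Q_1$ and $1+Q_2$, so $\det(k_{ij})=1-Q_1Q_2+Q_1^2Q_2^2$. Thus $\sigma_q$ is reducible exactly when
\begin{equation}\label{eq-f4}
(Q_1+Q_2)(1-Q_1Q_2+Q_1^2Q_2^2)=0 .
\end{equation}
The same computation shows that $\rho'_q$ is reducible exactly at the four primitive twelfth roots of unity. These must be the solutions of~(\ref{eq-f4}). They contain no coset of a group of roots of unity of order $>2$. So $|m_1\pm m_2|\leq2$, whence $|m_1|=|m_2|=1$. If $m_1=-m_2$, then~(\ref{eq-f4}) has two or infinitely many solutions. So we may assume that $m_1=m_2=1$, and~(\ref{eq-f4}) then forces $\varepsilon_1\varepsilon_2=1$. Finally, $p\ph(s_i)$ is a real matrix of finite order with an eigenvalue of multiplicity at least $3$, so all its eigenvalues are $\pm1$. Hence $\varepsilon_1=\varepsilon_2=\pm1$, and $\sigma$ is irreducible at this value of $q$.
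\end{proof}

\begin{lem}[A stable lattice]\label{lem-stable}
There is a lattice $\Lambda_1\subset V'\otimes\KK$ which is stable under $\sigma(B^+)$ and satisfies $\sigma(\delta)\Lambda_1=q\Lambda_1$. More precisely, $\sigma$ is isomorphic over $\CC(q)$ to $\rho_U$ with $q$ replaced by $Q=\varepsilon q$.
\end{lem}

\begin{proof}
This is the usual rigidity of Hecke algebra representations. Let $\sigma'$ denote the second representation, and set $\eta=Q-1$. Suppose that $\sigma\equiv\sigma'$ modulo $\eta^k$, as is the case for $k=1$. Write $\sigma\equiv(1+\eta^k\gamma)\sigma'$ modulo $\eta^{k+1}$. Then $\gamma:B\to\mathrm{End}(U)$ is a cocycle. Both representations satisfy~(\ref{eq-hecke}), so $\gamma(s^2)=0$ for every braid reflection $s$. Thus $\gamma$ factors through the finite group $W$ and is a coboundary. A conjugation then makes $\sigma$ and $\sigma'$ congruent modulo $\eta^{k+1}$. In the limit they are isomorphic over $\CC((\eta))$, hence over $\CC(q)$. We take for $\Lambda_1$ the image of $U\otimes\Oo$.
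\end{proof}

\subsection{Third step: atoms}

\begin{prop}[Atoms are preserved]\label{prop-atoms}
For a suitable lift $\ph$ and a suitable $u\in B'$, the map $b\mapsto u^{-1}\ph(b)u$ is an isomorphism $B\to B'$ which sends the atoms onto the atoms and $\delta$ to $\delta'$.
\end{prop}

\begin{proof}
Let $\omega=(1<w_1<\cdots<w_n=\delta)$ be a maximal chain. As before, $Z'$, $\ph(w_1)$ and the $\ph(z_{w_j})$ generate a subgroup $T_\omega\simeq\ZZ^n$ of $B'$. Let $F_\omega$ be a flat for it. By Lemmas~\ref{lem-twist}$(i)$ and~\ref{lem-stable}, the eigenvalues of $\sigma(z_{w_j})$ are $1$ and $Q^N$, and the eigenspaces for $Q^N$ form a complete flag. By Remark~\ref{rem-fitting}, $\Lambda_1$ is stable under all the coordinate projections in the eigenbasis of $T_\omega$. So Theorem~\ref{theo-apartment} gives an element $u_\omega\in F_\omega(\ZZ^n)$ with $\Lambda(u_\omega)=\Lambda_1$.

Suppose that $\omega$ and $\omega'$ differ in one term. Then $T_\omega$ and $T_{\omega'}$ share a subgroup $T_0\supset Z'$ of rank $n-1$. Both $u_\omega$ and $u_{\omega'}$ lie in $\Min(T_0)$, so they are equal by Proposition~\ref{prop-min}. By Hurwitz transitivity, $u=u_\omega$ is independent of $\omega$. We replace $\ph$ by its conjugate, so that $u=1$.

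Each atom $s$ is the term $w_1$ of some chain $\omega$. Write $\lambda_s=\lambda_0q^k$. By Lemmas~\ref{lem-two} and~\ref{lem-parameter}, $\nu(\ph(s))=k\un+e_i$ for some $i$. Proposition~\ref{prop-flat} then gives
$$\ph(s)=r_s\,\delta'^{\,k},\qquad\text{with $r_s$ an atom of $B'$.}$$

We claim that $\delta'^{\,k}$ is central. It is enough to show that $D=1-\lambda_0c'^{-k}$ is zero, since $p$ is injective on atoms. The map
$$D+E_{r_s}(qc'-1)=\lambda_0(\sigma(s)-1)c'^{-k}$$
has rank one, so $D$ has rank at most $2$. In type $\mathsf F_4$ we have $\lambda_0=\pm1$. Then $D$ is a noninvertible element of the field $\QQ[c']$, so $D=0$.

In case $(i)$, the map $D$ does not depend on $s$. Suppose that $D\neq0$. If some $M(r_s)$ is not contained in $\im D$, the rank condition forces $\ker D=\ker E_{r_s}(qc'-1)$. At $q=1$, this says that the hyperplane of $r_s$ is stable under $c'$, that is, $p(r_s)$ commutes with $c'$. Then $M(r_s^{-1}\delta')$ is a complement of $M(r_s)$ stable under $r_s$, so it is stable under $W'$. This is impossible. Hence $\im D$ contains all the $M(r_s)$. It is also stable under $c'$, so it is stable under $\sigma(B)$. As $n\geq3$, this contradicts the irreducibility of $U$. The claim follows.

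We may therefore change the lift so that $\ph(s)=r_s$ for every atom $s$. Then $\rho'\ph=\sigma$. Let $T_0\supset Z'$ be a subgroup of corank one of some $T_\omega$. Its conjugate by $\ph(\delta)$ is a subgroup $T_0'$ of $T_{\delta\omega\delta^{-1}}$. So $\Min(T_0')$ contains both $\ph(\delta)$ and $\delta'$. These two elements have the same lattice $q\Lambda_1$, so $\ph(\delta)=\delta'$.

Thus $\ph$ sends the Hurwitz orbit of factorizations of $\delta$ onto that of $\delta'$. It is therefore surjective, on the groups and on the atoms. It is injective because its kernel lies in $Z$ and it preserves lengths.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo-main}]
We may assume that $\ph$ is the isomorphism of Proposition~\ref{prop-atoms}. It induces an isomorphism $\psi:W\to W'$ which preserves the reflections and sends $c$ to $c'$. An admissible group is determined by its rank and its order, so we may assume that $W=W'$, with the same dual monoid.

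We use two facts on reflection groups. An automorphism of $W$ preserving the reflections is the product of an automorphism induced by $\GL(V)$ and of a Galois automorphism, coming from the field of definition of $W$~\cite{mm}. The Galois group of this field acts simply transitively on the conjugacy classes of regular elements of order $h$~\cite{rrs}. Both $\psi$ and the normalizer of $W$ in $\GL(V)$ preserve the class of $c$. So the Galois part of $\psi$ is trivial, and $\psi$ is induced by some $g\in\GL(V)$.

Let $g_*$ be a geometric automorphism of $B$, attached to $g$, which induces $\psi$. It preserves the braid reflections. So Proposition~\ref{prop-atoms} applies to it, without $\iota$ and without change of lift: some conjugate $u^{-1}g_*(\cdot)u$ preserves the atoms and $\delta$. Then $p(u)$ centralizes $c$, so it is a power of $c$. Multiplying $u$ by a power of $\delta$, we may assume that $p(u)=1$. Now $u^{-1}g_*(\cdot)u$ and $\ph$ both permute the atoms and induce $\psi$. As $p$ is injective on atoms, they are equal.
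\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-out}]
The homomorphism $\Nn/\CC^\times W\to\Out(B/Z)$ is onto by the theorem. Suppose that $g\in\Nn$ induces an inner automorphism. For a suitable path, $g_*(s)\in sZ$ for every braid reflection $s$. Since $g_*(s)$ or its inverse is a braid reflection, the eigenvalues of $\rho$ show that $g$ is linear and that $g_*(s)=s$. So $g$ acts on $W$ as an inner automorphism, and $g\in\CC^\times W$ by Schur's lemma.

The automorphisms of $B$ which are trivial on $B/Z$ are the maps $b\mapsto b\beta^{f(b)}$, where $f:B\to\ZZ$ is a homomorphism with $f(\beta)\in\{0,-2\}$. If $B^{\mathrm{ab}}=\ZZ$, then $f=0$, because $\ell(\beta)$ is a nonzero multiple of $n\geq3$. In type $\mathsf F_4$, the image of $\beta=\delta^6$ in $B^{\mathrm{ab}}=\ZZ^2$ is $(12,12)$, so the possible $f$ are the multiples of $(1,-1)$. The diagram automorphism inverts this infinite cyclic group, and complex conjugation centralizes it.
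\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-embedding}]
Let $\ph:B\to B'$ be injective. By the theorem, it is enough to show that $\ph^{-1}(Z')=Z$. The inclusion $\ph^{-1}(Z')\subset Z$ is clear. For a maximal chain $(w_j)$, the elements $\ph(\beta)$ and $\ph(z_{w_j})$ generate an abelian group of rank $n$. Together with $Z'$, they generate an abelian group $T$, and $T\simeq\ZZ^n$ because $B'$ has cohomological dimension $n$. So $\ph^{-1}(Z')\neq1$, and a power of $a=\ph(\beta)$ is central. Thus $\nu(a)=k\un$ for some $k$, and $aF(x)=F(x)\delta'^{\,k}$ for all $x$. It follows that $\delta'^{\,k}$ commutes with all the atoms $F(x)^{-1}F(x+e_i)$. These generate $B'$, so $a$ is central.
\end{proof}

\section{Table}\label{sec-table}

The table lists the admissible groups, with $G(2,2,n)=\mathsf D_n$ and $\mathsf D_3=\mathsf A_3$. Its last column is obtained from the normalizers of $W$ in $\GL(V)$, which are given in~\cite[\S3]{bmm}, by adjoining an antilinear element. By Corollary~\ref{cor-out}, this column is $\Out(B/Z)$, and it is also $\Out(B)$ outside type $\mathsf F_4$.

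$$\begin{array}{|c|c|c|c|}\hline
W & d_1 & h & \Nn/\CC^\times W\\ \hline
\mathsf A_n & 2 & n+1 & \ZZ/2\\
\mathsf B_n & 2 & 2n & \text{(not covered, see \cite{cc})}\\
G(e,e,n),\ e\geq2,\ (e,n)\neq(2,4),(3,3) & \min(e,n) & (n-1)e & \text{dihedral of order }2\gcd(e,n)\\
\mathsf D_4 & 2 & 6 & \mathfrak S_3\times\ZZ/2\\
G(3,3,3) & 3 & 6 & \mathfrak S_4\\
\mathsf F_4 & 2 & 12 & \ZZ/2\times\ZZ/2\\
\mathsf H_3,\ \mathsf H_4 & 2 & 10,\ 30 & \ZZ/2\\
\mathsf E_6,\ \mathsf E_7,\ \mathsf E_8 & 2 & 12,\ 18,\ 30 & \ZZ/2\\
G_{24},\ G_{29},\ G_{33} & 4 & 14,\ 20,\ 18 & \ZZ/2\\
G_{27},\ G_{34} & 6 & 30,\ 42 & \ZZ/2\\ \hline
\end{array}$$

\end{document}
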